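\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}

\begin{document}

\title{An inverse theorem for extremal Szemer\'edi--Trotter examples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Between $N$ points and $N$ lines in the real plane there are $O(N^{4/3})$ incidences. We classify the configurations attaining this bound up to a constant factor. After a projective transformation, a positive proportion of the incidences belong to a standard example with $O(N)$ points and lines, whose homogeneous coordinates are the integers of a number field of bounded discriminant lying in two dual boxes. The same holds for $m$ points and $n$ lines away from the ends of the nontrivial range. For configurations with $N^{4/3-\epsilon}$ incidences, which Katz and Silier described by $O(N^{1/3})$ real parameters, we show that a dense part has no continuous parameters beyond those of a projective transformation.
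\end{abstract}

\section{Introduction}

A point and a line form an \emph{incidence} when the point lies on the line. The largest possible number of incidences was found by Szemer\'edi and Trotter \cite{ST} in the real plane, and by T\'oth \cite{To} and Zahl \cite{Za} in the complex plane.

\begin{thm}[Szemer\'edi--Trotter]\label{ST}
Between $m$ points and $n$ lines there are $O((mn)^{2/3}+m+n)$ incidences.
\end{thm}

Our subject is the case of near equality.

\bigskip
{\bf Inverse Szemer\'edi--Trotter problem} Describe the configurations of $m$ points and $n$ lines having at least $(mn)^{2/3}/K$ incidences.
\bigskip

We say \emph{extremal} when $K$ is a constant and \emph{near-extremal} when $K$ is a small power of $m$. The known extremal examples are arithmetic, and they suggest the following definition.

\begin{defn}
Let $F\subset\RR$ be a number field of degree $d$, and let $X_i,Y_i\ge1$ satisfy $X_1Y_1=X_2Y_2=X_3Y_3$. The \textbf{standard example} with these data consists of the points $[x_1:x_2:x_3]$ and the lines $[y_1:y_2:y_3]$ with $x_i,y_i\in\OO_F$, where all conjugates of $x_i$ have modulus at most $X_i$ and all conjugates of $y_i$ have modulus at most $Y_i$. A point lies on a line when $x\cdot y=0$.
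\end{defn}

It has $O_F((X_1X_2X_3)^d)$ points and $O_F((Y_1Y_2Y_3)^d)$ lines. With $F=\QQ$, the choice $X=(N^{1/2},N^{1/2},1)$ gives the grid of Erd\H{o}s, and $X=(N^{1/3},N^{2/3},1)$ gives that of Elekes \cite{El}. Examples over other fields were found by Guth and Silier \cite{GS} and by Currier \cite{Cu}.

Less has been known in the converse direction. The papers \cite{SS,DSS} treat point sets that are assumed to be lattices or products. Katz and Silier \cite{KS} proved that a dense part of any near-extremal configuration of $N$ points and $N$ lines comes from a recipe with $O(N^{1/3})$ real parameters. Their parallel theorem for unit circles has since been made vacuous by the power saving for unit distances \cite{OAI}. Currier, Solymosi and Yu \cite{CSY}, using the rank bounds of \cite{DGOS}, proved that in an extremal configuration a positive proportion of the points have $O_K(1)$ degrees of freedom once the incidence pattern is given. They asked for a description that does not use that pattern.

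We prove that the standard examples are the only extremal ones.

\begin{thm}[Inverse theorem]\label{main}
For every $K\ge2$ and $\gamma>0$ there is $C$ with the following property. Suppose $m\le n^{2-\gamma}$ and $n\le m^{2-\gamma}$, and let $J$ be a set of at least $(mn)^{2/3}/K$ incidences between at most $m$ points and at most $n$ lines in the real plane. Then a projective transformation takes at least $(mn)^{2/3}/C$ incidences of $J$ into a standard example with
\[
|\mathrm{disc}\,F|\le C,\qquad (X_1X_2X_3)^d\le Cm,\qquad (Y_1Y_2Y_3)^d\le Cn.
\]
\end{thm}

The standard example obtained has $O(m)$ points and $O(n)$ lines, so it is itself extremal. Applying the theorem repeatedly covers all but $\epsilon(mn)^{2/3}$ of the incidences of any configuration in this range by $O_{\epsilon,\gamma}(1)$ projective images of such examples.

Our second theorem concerns near-extremal configurations. Represent points and lines by vectors $x_p,y_\ell$. A \emph{deformation} of a set $J$ of incidences is a choice of $\dot x_p,\dot y_\ell\in\CC^3$ with $\dot x_p\cdot y_\ell+x_p\cdot\dot y_\ell=0$ for all $(p,\ell)\in J$. It is \emph{trivial on $S$} if for some matrix $A$ we have $\dot x_p\in Ax_p+\CC x_p$ for all $p\in S$.

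\begin{thm}[Rigidity]\label{rigid}
There is an absolute constant $C$ with the following property. Let $J$ be a set of at least $(mn)^{2/3}/K$ incidences between at most $m$ points and at most $n$ lines in the complex plane, where $K\ge2$ and $K^C\le\min(m^2/n,n^2/m)$. Then there is a set $S$ of points, carrying at least $K^{-C}(mn)^{2/3}$ incidences of $J$, on which every deformation of $J$ is trivial. Four points of $S$ form a projective frame in which all points of $S$ have algebraic coordinates.
\end{thm}

For $m=n=N$ and $K=N^\epsilon$, the $N^{1/3}$ real parameters of \cite{KS} are thus replaced by the eight of a projective transformation. Proposition \ref{seed} adds that, in the real plane, $N^{1-O(\epsilon)}$ of the points can be constructed with a ruler from $N^{O(\epsilon)}$ algebraic ones. We do not prove Theorem \ref{main} with $C$ polynomial in $K$, so the classification of near-extremal examples remains open, as does the case $\gamma=0$.

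Theorem \ref{rigid} comes first. An optimal weighting of the incidences satisfies the $L^{3/2}\to L^3$ inequality of the Radon transform (see \cite{Ch}) with constant $1$. Quadratic forms make this inequality an equality to second order. A nontrivial deformation would give further cases of equality, and would violate the inequality at third order. The passage from entropy to such inequalities is the duality of \cite{AG,CC}. The borderline eigenvalue $1/2$ that appears is the threshold in \.Zuk's criterion \cite{Zu}.

For Theorem \ref{main}, rigidity of a cell of bounded size supplies a number field and a crude bound on heights. The idea that a few cells generate the whole configuration is due to \cite{KS,CSY}. We then show that any height bound which is not sharp improves itself. Collinear points in a small cell satisfy linear relations with simple coefficients. Freiman's theorem and rigidity then make the cell a lattice, and one cell controls the rest. Optimized subgraphs, entropy, the product formula and derivations also appear in \cite{OAI}, where they serve to rule configurations out.

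\section{Extremal configurations and cell decompositions}

The letters $C$ and $c$ denote large and small positive constants, which may change from line to line, and $A\lesssim B$ means $A\le CB$. Every statement has a dual, with points and lines exchanged, which we use freely. It is convenient to write $m=a^2b$ and $n=ab^2$, so that a typical line has $a$ points and a typical point has $b$ lines.

\begin{defn}
An \textbf{$(a,b;K)$-configuration} is a set $J$ of at least $a^2b^2/K$ incidences involving at most $Ka^2b$ points and $Kab^2$ lines. It is \textbf{regular} if each of its lines is in at least $a/K$ of these incidences and each of its points is in at least $b/K$. When $K$ is bounded we speak of an \textbf{$(a,b)$-configuration}. The \textbf{size} of a set $X$ of points, $Y$ of lines, or $J'$ of incidences is
\[
[X]=|X|/a^2b,\qquad [Y]=|Y|/ab^2,\qquad [J']=|J'|/a^2b^2.
\]
\end{defn}

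We always assume $K\ge2$ and $a,b\ge K^C$. By the points of a line we mean those incident to it in the configuration under discussion. Theorem \ref{ST} says that the incidences between $X$ and $Y$ have size
\begin{equation}\label{st}
\lesssim([X][Y])^{2/3}+[X]/b+[Y]/a.
\end{equation}
In particular a set of points of small size carries few incidences. So does a collinear set, which carries at most $Ka^2b+Kab^2$. We also use the equivalent statement that $O(M^2/r^3+M/r)$ lines contain $r\ge2$ or more of $M$ given points.

Repeatedly deleting lines with fewer than $a/4K^2$ incidences and points with fewer than $b/4K^2$ removes at most half of $J$. It leaves a regular $(a,b;4K^2)$-configuration. We call this \emph{pruning}.

\begin{lem}[Expansion]\label{expand}
Let $J$ be regular and let $X$ be a set of its points of size $x\ge K^C/a$. The lines having at least $xa/2K^2\ge2$ incidences with $X$ form a set of size at least $K^{-C}x^{1/2}$, and their incidences with $X$ have size at least $x/2K$.
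\end{lem}

\begin{proof}
The incidences at $X$ have size at least $x/K$, and the other lines account for at most $x/2K$. Now apply \eqref{st}.
\end{proof}

A \emph{round} consists of joining pairs of available points, or intersecting pairs of available lines. If $a\le b$, the lemma and its dual take us from size $x\le1$ to size $K^{-C}$ in $O(\log\log(10/x))$ rounds.

\begin{lem}[Cell decomposition]\label{cells}
Consider a set of real incidences involving at most $Ka^2b$ points and $Kab^2$ lines, and let $1\le a'\le a$. After discarding incidences of size $O(K/a'+K/b)$, the points fall into $O((a/a')^2)$ cells of $O(Ka'^2b)$ points each. Each line is cut into $O(a/a')$ intervals, each containing incidences from at most one cell.
\end{lem}

\begin{proof}
The polynomial partitioning theorem \cite{GK} gives a curve of degree $D\lesssim a/a'$ whose complement has $O(D^2)$ components, each with $O(Ka'^2b)$ points. Discard the incidences at points of the curve. A line not contained in the curve loses at most $D$. The at most $D$ lines contained in it lose at most $Ka^2b+D^2$ in total.
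\end{proof}

\begin{cor}\label{onecell}
Let $J$ be a real $(a,b)$-configuration, and let $a'\le a$ and $b$ be large enough. Suppose each line is cut into $O(a/a')$ prescribed intervals. Then $J$ contains an $(a',b)$-configuration in which the points of each line lie in one prescribed interval.
\end{cor}

\begin{proof}
Apply Lemma \ref{cells} and take the common refinement of the two systems of intervals. There are $O(a^2b^2/a')$ intervals in all, so we can discard those with fewer than $ca'$ incidences. Some cell retains $\gtrsim a'^2b^2$ incidences. It has $\lesssim a'b^2$ lines by the bound on rich lines, and $\gtrsim a'b^2$ lines by \eqref{st}. Keep one interval on each of them.
\end{proof}

\section{The entropy method and rigidity}

We prove Theorem \ref{rigid} for $(a,b;K)$-configurations. The first step is to weight the incidences so that no bounded change of weights makes the configuration noticeably more extremal.

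\begin{lem}\label{optimal}
For $0<\delta<1/2$ there is $C_\delta$ such that every complex $(a,b;K)$-configuration $J$ with $a,b\ge K^{C_\delta}$ carries a probability measure $\mu$, with atoms at most $K^{C_\delta}/a^2b^2$, for which
\[
\EE_\mu f(p)g(\ell)\le(e/\delta)^\delta\,\|f\|_{L^{3/2}(\mu)}\|g\|_{L^{3/2}(\mu)}
\qquad\text{whenever }1\le f,g\le\delta^{-1/2}.
\]
\end{lem}

\begin{proof}
By \eqref{st} we may delete the points with more than $K^Cb$ incidences and the lines with more than $K^Ca$, losing at most half of $J$. Let $\mu_0$ be uniform on what remains. For a probability measure $\nu$ on these incidences put
\[
Z_\nu(p,\ell)=\log\frac{\nu(p)^2\nu(\ell)^2}{\nu(p,\ell)^3},\qquad \cE(\nu)=\EE_\nu Z_\nu .
\]
Thus $\cE$ is three times the joint entropy minus twice each marginal entropy, and $\cE(\mu_0)\ge-C\log K$.

Suppose $\nu\le M\mu_0$, put $W=(MK)^C$, and assume $a,b\ge W^3$. We claim that $\cE(\nu)\lesssim\log\log W$. The quantities $u=a^2b\,\nu(p)$, $v=ab^2\nu(\ell)$ and $w=a^2b^2\nu(p,\ell)$ are at most $W$, and $Z_\nu=\log(u^2v^2/w^3)$. Incidences with $w<W^{-2}$ contribute at most $O(1)$ to $\cE(\nu)$. The other incidences with $Z_\nu>0$ have $Z_\nu\le10\log W$, and they fall into $O(\log^3W)$ classes according to the dyadic values of $u,v,w$. In one class the points have size $\lesssim1/u$ and the lines have size $\lesssim1/v$. By \eqref{st} the class has mass
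\[
\lesssim w(uv)^{-2/3}+wK/\min(a,b)\lesssim e^{-Z_\nu/3}+1/W.
\]
So those with $Z_\nu>12\log\log W$ have total mass $O(1/\log W)$. This proves the claim.

Let $\mu$ maximize $\cE(\nu)-\delta\log\|\nu/\mu_0\|_\infty$ among $\nu\le K^{\kappa}\mu_0$. The two bounds on $\cE$ give $\|\mu/\mu_0\|_\infty\le K^{C'_\delta}$, with $C'_\delta$ independent of $\kappa$. Choose $\kappa=C'_\delta+\log_2(1/\delta)$. Then
\begin{equation}\label{max}
\cE(\nu)\le\cE(\mu)+\delta\log\|\nu/\mu\|_\infty\qquad\text{for all }\nu\le\mu/\delta.
\end{equation}
Let $D,D_P,D_L$ be the relative entropies of $\nu$ and its two marginals with respect to $\mu$ and its marginals. Then
\[
\cE(\nu)-\cE(\mu)=(\EE_\nu Z_\mu-\EE_\mu Z_\mu)-3D+2D_P+2D_L .
\]
Applying \eqref{max} to $\mu+t(\mu-\nu)$ and letting $t\downarrow0$ shows that the bracket is at least $-\delta$. Hence $2D_P+2D_L-3D\le\delta\log(e/\delta)$.

Now take $\nu=fg\mu/\EE_\mu fg$. Jensen's inequality gives $\EE_\nu\log f\le\frac23D_P+\log\|f\|_{3/2}$, and likewise for $g$. Since $\log\EE_\mu fg=\EE_\nu\log f+\EE_\nu\log g-D$, the lemma follows.
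\end{proof}

Next we study the limiting situation $\delta=0$. We represent points and lines by unit column vectors, with incidence meaning $\ell^*p=0$.

\begin{lem}\label{third}
Let $\cA_P,\cA_L$ be $\sigma$-algebras on a probability space such that
\begin{equation}\label{hyper}
\EE fg\le\|f\|_{3/2}\|g\|_{3/2}
\end{equation}
for all real $\cA_P$-measurable $f$ and $\cA_L$-measurable $g$. Let $p$ and $\ell$ be random unit vectors in $\CC^3$, measurable for $\cA_P$ and $\cA_L$ respectively, with $\ell^*p=0$ and $\EE pp^*=I/3$.
\begin{enumerate}
\item $\EE(\ell\ell^*\mid\cA_P)=\frac12(I-pp^*)$ and $\EE(pp^*\mid\cA_L)=\frac12(I-\ell\ell^*)$.
\item Let $\dot p\perp p$ and $\dot\ell\perp\ell$ lie in $L^4(\cA_P)$ and $L^4(\cA_L)$, with $\ell^*\dot p+\dot\ell^*p=0$. Then $\dot p=(I-pp^*)Ap$ almost surely, for a constant matrix $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u\in L^4(\cA_P)$ and $v\in L^4(\cA_L)$ be real with mean zero. We have
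\[
\|1+tu\|_{3/2}=1+\tfrac14t^2\,\EE u^2-\tfrac1{24}t^3\,\EE u^3+O(t^4).
\]
Put $f=1+tu$ and $g=1+tv$ in \eqref{hyper}. The second order terms give $\EE u^2+\EE v^2-4\EE uv\ge0$. Call $(u,v)$ \emph{critical} if equality holds. Critical pairs form the kernel of a nonnegative quadratic form. So they form a vector space, and they satisfy $\EE(v\mid\cA_P)=u/2$ and $\EE(u\mid\cA_L)=v/2$. Since $t$ can have either sign, the third order terms give $\EE u^3+\EE v^3=0$ for every critical pair. By polarization,
\begin{equation}\label{cubic}
\EE u_1u_2u_3+\EE v_1v_2v_3=0
\end{equation}
for any three critical pairs. This extends to complex pairs whose real and imaginary parts are critical, which we also call critical.

Summing the quadratic inequality over entries gives a test for matrix-valued $U,V$, with $|\cdot|$ the Hilbert--Schmidt norm. If $\EE U=0$ and $4\EE\tr(V^*U)=\EE|U|^2+\EE|V|^2$, then $\EE V=0$ and corresponding entries of $U$ and $V$ are critical. The matrices
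\[
U=pp^*-I/3,\qquad V=I/3-\ell\ell^*
\]
pass this test, because $\tr(V^*U)=1/3$ and $|U|^2=|V|^2=2/3$. This proves (1).

For (2), each matrix $A$ gives a solution $\dot p_A=(I-pp^*)Ap$, $\dot\ell_A=-(I-\ell\ell^*)A^*\ell$. Subtracting one of these, we may assume that $\dot p$ is orthogonal in $L^2$ to every $\dot p_A$. Put
\[
\Phi=\dot p\,p^*,\qquad\Psi=-\ell\,\dot\ell^*,\qquad w=\ell^*\dot p=-\dot\ell^*p .
\]
As $\EE\dot p_A^*\dot p=\tr(A^*\EE\Phi)$, we have $\EE\Phi=0$. Also $\tr(\Psi^*\Phi)=|w|^2$, and (1) gives $\EE|w|^2=\frac12\EE|\dot p|^2=\frac12\EE|\dot\ell|^2$. So $(\Phi,\Psi)$ passes the test as well. By \eqref{cubic},
\[
0=\EE\tr(\Phi^*\Phi\,U)+\EE\tr(\Psi^*\Psi\,V)=\tfrac23\,\EE|\dot p|^2+\tfrac13\,\EE|\dot\ell|^2 .
\]
Hence $\dot p=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Take $\mu$ from Lemma \ref{optimal}. When $C$ is large in terms of $\delta$, every collinear set of points has mass at most $\delta$. We can therefore apply a linear map so that $\EE pp^*=I/3$. This is Forster's isotropic position \cite{Fo}, obtained by minimizing $\EE\log|gp|$ over $g\in SL_3(\CC)$. A deformation amounts to vectors $\dot p\perp p$ and $\dot\ell\perp\ell$ with $\ell^*\dot p+\dot\ell^*p=0$.

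We claim that if $\delta$ is a small enough absolute constant, each deformation is trivial on a set of mass at least $0.99$. If not, take counterexamples with $\delta\to0$. In each of them, consider the infimum of the $r$ such that $\mu(|\dot p-\dot p_A|>r)\le0.01$ for some $A$. It is positive, because there are finitely many sets of points and triviality on a given set is a closed condition. Rescale so that it equals $1$, and subtract a trivial deformation so that $\mu(|\dot p|>2)\le0.01$.

Pass to the ultraproduct with its Loeb measure, and take standard parts. The $\sigma$-algebras generated by internal sets of points and of lines satisfy \eqref{hyper}, so Lemma \ref{third}(1) holds. The directions of $\dot p$ and $\dot\ell$ are defined in the limit, although their lengths could a priori be infinite. Let $\phi(t)$ and $\psi(t)$ be the probabilities that $|\dot p|>t$ and that $|\dot\ell|>t$.

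If $\xi\perp p$ is the unit vector in the direction of $\dot p$, then $\EE(|\ell^*\xi|^2\mid\cA_P)=1/2$. So $|\ell^*\xi|>1/2$ with conditional probability at least $1/3$, and on this event $|\dot\ell|\ge|\dot p|/2$. Now \eqref{hyper} gives $\phi(2t)/3\le(\phi(2t)\psi(t))^{2/3}$. Together with the symmetric bound, this says
\[
27\phi(2t)\le(27\psi(t))^2,\qquad 27\psi(2t)\le(27\phi(t))^2 .
\]
Since $27\phi(2)<1$, the tails decay faster than any power. So $\dot p,\dot\ell\in L^4$, and Lemma \ref{third}(2) gives $\dot p=\dot p_A$ almost surely. Then most of our counterexamples satisfy $\mu(|\dot p-\dot p_A|>1/2)\le0.01$, contrary to the normalization. The claim follows.

The deformations trivial on a given set form a subspace, and a complex vector space is not a finite union of proper subspaces. So one set $S$ of mass at least $0.99$ works for all deformations. It carries at least $K^{-C}a^2b^2$ incidences and contains four points in general position.

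Use these four points as a frame, and normalize one coordinate of each point and line to be $1$. Applying a derivation of the field generated by the coordinates gives a deformation. Its matrix $A$ has the four frame points as eigenvectors, so it is scalar. Thus every derivation kills the coordinates of $S$, and they are algebraic.
\end{proof}

\section{Seeds and heights}

From now on configurations are real. We apply rigidity to a very small cell and grow that cell back to full size. A chain of successive decompositions would lose a constant factor at every scale, so we decompose at each scale separately.

\begin{prop}\label{seed}
For $\kappa\ge1$ there is $C=C(\kappa)$ with the following property. Every $(a,b;K)$-configuration with $K^C\le a\le b\le a^\kappa$ has a set of at most $K^C$ points from which $C\log\log a$ rounds produce a set of its points of size at least $K^{-C}$. These initial points have algebraic coordinates in a frame formed by four of them. The coordinates can be taken from a finite set depending only on $K$ and $\kappa$.
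\end{prop}

\begin{proof}
Prune. Let $\eta$ be a small absolute constant, put $\theta=1-1/(10\kappa)$, and let $a_j=a^{\theta^j}$ and $b_j=b^{\theta^j}$. Let $k$ be the last index with $a_k\ge K^{C_1}$, where $C_1$ is large in terms of $\eta$ and $\kappa$. Then $k\lesssim\kappa\log\log a$.

For each $1\le j\le k$, apply Lemma \ref{cells} to the whole configuration with $a'=a_j$. Discard the incidences of a line with a cell if there are fewer than $a_j^{1-\eta}$. Each cell is left with $\lesssim K^2a_j^{1+3\eta}b^2$ lines. Apply the dual lemma inside each cell with $b'=b_j$. This divides the incidences into classes with at most $a_j^{1+O(\eta)}b_j^2$ lines each, and what we discarded has size at most $K^Ca_j^{-\eta}$. Each line is cut into $O(a/a_j)$ intervals and each pencil into $O(b/b_j)$ intervals, with the incidences of an interval in a single class.

A \emph{$j$-block} is an intersection of classes from the levels $1,\dots,j$, and the $0$-block is the whole configuration. The numbers of cut points form geometric series. So there are $O(Ka^2b^2/a_j)$ pairs of a $j$-block and one of its lines, and $O(Ka^2b^2/b_j)$ pairs of a $j$-block and one of its points. For $j\ge1$, repeatedly delete the incidences of such a pair when they number fewer than $a_j^{1-\eta}$, respectively $b_ja_j^{-\eta}$. All our deletions have total size at most $K^C\sum_ja_j^{-\eta}<1/2K$, so some incidence survives. Consider the chain of blocks containing it.

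The $j$-block is a regular $(a_j,b_j;a_j^{O(\eta)})$-configuration. Indeed, the bound on rich points limits its number of points, and \eqref{st} turns its minimum degrees into a lower bound on its incidences. Theorem \ref{rigid} applies to the $k$-block, which has at most $K^C$ points. It gives a set of algebraic points of size at least $a_k^{-1/10}$ in that block.

A set of size $a_{j+1}^{-1/10}$ in the $(j+1)$-block has size at least $a_j^{-2/5}$ in the $j$-block. Four applications of Lemma \ref{expand} raise this to $a_j^{-1/10}$. After $4k$ rounds we reach the whole configuration, and $O(\log\log a)$ further rounds finish the construction.

For the last assertion, note that for fixed $K$ and $\kappa$ the $k$-blocks have finitely many incidence patterns. Exhaust $\overline\QQ$ by finite sets. If none of them sufficed, choose for each a $k$-block for which it fails. The ultraproduct of these blocks is a finite configuration over a field of characteristic zero, and its coordinates embed in $\CC$. By Theorem \ref{rigid}, a large enough set of its points has coordinates satisfying fixed integer polynomials. The same then holds for most of the chosen blocks, a contradiction.
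\end{proof}

We now set up heights. Let $F\subset\RR$ be a number field of degree $d$. From here on, constants may depend on $F$ and on the bound for $K$. The letter $v$ runs over the finite places and $\sigma$ over the $d$ embeddings in $\CC$, normalized so that $\prod_v|x|_v\prod_\sigma|\sigma x|=1$. Write
\[
h(x)=\sum_v\log^+|x|_v+\sum_\sigma\log^+|\sigma x| .
\]
For $t\ge1$, an element with $h(x)\le t$ is a quotient of two integers of $F$ whose conjugates are at most $e^{O(t)}$. So there are at most $e^{O(t)}$ such elements.

\begin{defn}
\textbf{Weights} are positive numbers with $\lambda_1\lambda_2\lambda_3=1$. For $x\in F^3$ put $\|x\|_v=\max_i|x_i|_v$ and $\|x\|_\sigma^2=\sum_i\lambda_i^2|\sigma x_i|^2$. The \textbf{height} of the point $[x]$ is $H=\prod_v\|x\|_v\prod_\sigma\|x\|_\sigma$. For lines we use the weights $\lambda_i^{-1}$. The \textbf{distance} between two real points, or two real lines, is the sine of their angle in the weighted inner product on $\RR^3$.
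\end{defn}

Taking a cross product shows that the line $\ell$ through $p$ and $p'$ satisfies
\begin{equation}\label{join}
H(\ell)\le H(p)H(p')\dist(p,p').
\end{equation}
Among $r\ge2$ points of a line, two are at distance $O(1/r)$. By the finiteness of the class number and the unit theorem, each point has a representative $\hat p\in\OO_F^3$ with
\begin{equation}\label{rep}
\prod_v\|\hat p\|_v\gtrsim1,\qquad H(p)^{1/d}\lesssim\|\hat p\|_\sigma\lesssim H(p)^{1/d}\quad\text{for all }\sigma .
\end{equation}
So the points of height at most $\Lambda$ lie in a box with sides $X_i=C\Lambda^{1/d}/\lambda_i$. Either they are collinear, or all $X_i\ge1$ and they number $O(\Lambda^3)$.

Call a convex body $B\subset(F\otimes\RR)^r$ \emph{admissible} if $\theta B\subset B$ whenever all conjugates of $\theta\in F\otimes\RR$ have modulus at most $1$. The next lemma is a form of Minkowski's second theorem, as in \cite{BV}.

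\begin{lem}\label{box}
Let $M\subset F^3$ be a finitely generated $\OO_F$-module of rank $3$, and let $B$ be admissible. In a suitable basis and for suitable weights, every nonzero vector of $M\cap B$ has $H^3\lesssim\vol B/\covol M$.
\end{lem}

\begin{proof}
Choose $F$-independent $e_1,e_2,e_3\in M$ greedily, with minimal norms $\mu_1\le\mu_2\le\mu_3$ with respect to $B$. Let $(\omega_j)$ be an integral basis. The convex hull $\Delta$ of the vectors $\pm\omega_je_i/\mu_i$ lies in $CB$. The successive minima of $M$ as a lattice are at least the $\mu_i$, each repeated $d$ times. By Minkowski's second theorem,
\[
\vol\Delta\gtrsim[M:\textstyle\sum\OO_Fe_i]\,\vol B .
\]
Hence the index is bounded, $B\subset C\Delta$, and $(\mu_1\mu_2\mu_3)^{-d}\lesssim\vol B/\covol M$. Use the basis $(e_i)$ and weights proportional to $\mu_i$.
\end{proof}

The heights we are aiming for are $(a^2b)^{1/3}$ for points and $(ab^2)^{1/3}$ for lines. A bound close to these spreads from a sparse set to a dense one at little cost.

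\begin{lem}\label{saturate}
Let $J$ be a regular $(a,b;K)$-configuration with $K$ fixed and $a\le b$ large. There is $c_0=c_0(K)>0$ with the following property. Suppose a set of its points, of size $x\in[a^{-1/2},1]$, is defined over $F$ with $H\le(a^2b)^{1/3}e^E$, where $E\ge0$. Then the same holds for a set of size at least $c_0$, with $E$ replaced by $E'\lesssim(E+1)\log^C(3/x)$. These points have $\gtrsim a^2b^2$ incidences with lines over $F$ of height $\lesssim(ab^2)^{1/3}e^{2E'}$.
\end{lem}

\begin{proof}
The lines given by Lemma \ref{expand} contain $\gtrsim xa$ of the points. By \eqref{join} they have height $\lesssim(ab^2)^{1/3}e^{2E}/x$. The dual step is the same. So each round replaces $E$ by at most $2E+\log(1/x)+O(1)$, and $O(\log\log(10/x))$ rounds suffice.
\end{proof}

Each round at most doubles $\log H$. So Proposition \ref{seed} gives our starting point.

\begin{cor}\label{crude}
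Fix $K$ and $\kappa$. There is a number field $F_0\subset\RR$ with the following property. Every $(a,b;K)$-configuration with $a$ large and $a\le b\le a^\kappa$ has a set of points of size $\gtrsim1$ which are defined over $F_0$ and have $\log H\lesssim(\log a)^{C(\kappa)}$. Here the weights are $1$ and the frame is formed by four points of the configuration.
\end{cor}

\section{Linear relations inside a cell}

A small cell has small height in its own frame. We want the vectors $\hat p$, which are normalized in the global frame, to inherit simple linear relations from it. This can fail for points that are $v$-adically close to a line determined by the change of frame. The next lemma shows that such clustering forces many $v$-adic coincidences, which the product formula then limits.

For vectors with $\|\cdot\|_v=1$, define $\dist_v(p,p')=\|p\times p'\|_v$ and $\dist_v(p,\ell)=|p\cdot\ell|_v$. The first is an ultrametric. If $p$ and $p'$ are both within $\rho$ of both $\ell$ and $\ell'$, then
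\begin{equation}\label{transverse}
\dist_v(p,p')\dist_v(\ell,\ell')\le\rho .
\end{equation}
This follows from $(p\times p')\times\ell=(p\cdot\ell)p'-(p'\cdot\ell)p$.

\begin{lem}\label{spread}
Let $\epsilon>0$, and let $J$ be a regular $(s,s)$-configuration over $F$ with $s$ large in terms of $\epsilon$. Suppose a proportion $\beta\ge s^{-1/10}$ of its points lie within $v$-adic distance $\rho<1$ of some line. Then a proportion $\gtrsim_\epsilon\beta^{1+\epsilon}$ of the pairs of a point and a line of $J$ satisfy $0<\dist_v(p,\ell)\le\rho^{c_\epsilon}$. The constants do not depend on $v$ or $\rho$.
\end{lem}

\begin{proof}
Call a point \emph{$(\rho,c)$-heavy} if the points of $J$ within $\rho$ of it have size at least $c\beta^2$, and likewise for lines. The linear terms of \eqref{st} will total $O(1/s)$, which is negligible throughout.

\textit{Claim.} For each $c>0$ there is $c'>0$ with the following property. If $Y$ is a set of lines of $J$ within $\rho$ of a point $z$, and $[Y]\ge c\beta$, then more than half of the incidences on $Y$ involve a $(\rho^{1/2},c')$-heavy point or line.

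To see this, count the other incidences. The points within $\rho^{1/2}$ of $z$ form one ball. If it is not heavy, it contributes size $\lesssim(c'\beta^2[Y])^{2/3}$. For any other point, \eqref{transverse} shows that the lines of $Y$ through it lie in one ball of radius $\rho^{1/2}$. So if $Y_i$ are the intersections of $Y$ with the balls that are not heavy, the sets $X_i$ of these other points on them are disjoint. Their incidences have size
\[
\lesssim\sum_i([X_i][Y_i])^{2/3}\lesssim\Big(\sum_i[Y_i]^2\Big)^{1/3}\le(c'\beta^2[Y])^{1/3}.
\]
Both bounds are much less than $[Y]$ when $c'$ is small. This proves the claim.

The dual claim, applied to the given points, yields incidences of size $\gtrsim\beta$ involving heavy elements. By \eqref{st}, the heavy points or the heavy lines have size $\gtrsim\beta^{3/2}$.

Now suppose the $(\rho,c)$-heavy points have size $x\gtrsim\beta^{3/2}$. Call a line \emph{poor} if at most half of its incidences involve a $(\rho^{1/2},c')$-heavy element. Let $Z$ be a $(\rho,c)$-heavy ball of points. By the claim, the poor lines meeting $Z$ have size less than $c''\beta$, where $c''$ is as small as we like if $c'$ is small. Since $[Z]\ge c\beta^2$, \eqref{st} shows that they carry less than half of the incidences at $Z$. Summing over $Z$ and using \eqref{st} again, we find that the lines that are not poor have size $\gtrsim x^{1/2}$. So incidences of size $\gtrsim x^{1/2}$ involve a $(\rho^{1/2},c')$-heavy element. Hence such points or such lines have size $\gtrsim x^{3/4}$.

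After $O_\epsilon(1)$ repetitions of this step or its dual, the $(\rho^{c_\epsilon},c_\epsilon)$-heavy points, say, have size $\gtrsim_\epsilon\beta^\epsilon$. By \eqref{st}, the lines meeting the ball around any one of them have size $\gtrsim_\epsilon\beta$. This gives the required pairs, since only a proportion $O(s^{-2})$ of all pairs have distance zero.
\end{proof}

\begin{prop}\label{relations}
Let $J$ be an $(a,b)$-configuration over $F$ with $a\le b$, whose points have $H\le(a^2b)^{1/3}e^E$, where $E$ is large. Let $E^{10}\le s\le a'\le a$. Let $J'\subset J$ be an $(a',b)$-configuration in which the points of each line lie in an arc of length $O(a'/a)$. Then $J'$ contains an $(s,b)$-configuration $Q$ in which any three distinct points of a line satisfy
\[
\hat p_3=\theta_1\hat p_1+\theta_2\hat p_2,\qquad h(\theta_1),h(\theta_2)\le t(\log s)^C .
\]
Here $C$ is absolute, and $t=E^{o(1)}$ as $E\to\infty$, uniformly in $s$. The points of each line of $Q$ lie in an arc of length $O(s/a)$, and may be required to lie in one of $O(a'/s)$ prescribed intervals.
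\end{prop}

\begin{proof}
\textit{Reduction to an $(s,s)$-configuration.} Corollary \ref{onecell} gives an $(s,b)$-configuration $Q_0\subset J'$ satisfying the last sentence. Cut each pencil into arcs of length at most $s/b$. Let $J_0\subset Q_0$ be an $(s,s)$-configuration in which the lines through each point lie in one such arc. It is enough to show that every such $J_0$ contains a regular $(s,s)$-configuration with the required relations. Indeed, the dual of Corollary \ref{onecell} then lets us extract these one after another, removing their lines each time, until half of $Q_0$ is gone. By then we have removed $\gtrsim sb^2$ lines, each with $\gtrsim s$ extracted incidences. We let $Q$ be the union of the extracted configurations.

\textit{The change of frame.} Apply Corollary \ref{crude} to $J_0$ and prune. We may then assume that $J_0$ is regular, and that in a frame formed by four points of $J$ all its points and lines have $\log H\lesssim t_0:=(\log s)^C$. The change of frame is a matrix $g\in GL_3(F)$. Write $\hat p=\theta_p\,gx_p$, where $x_p\in\OO_F^3$ has conjugates at most $e^{O(t_0)}$. For $w=v$ or $w=\sigma$ put
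\[
e_w(p)=\log\frac{\|g\|_w\|x_p\|_w}{\|gx_p\|_w}\ge0,
\]
using unweighted norms on the source and operator norms for $g$. If $e_w(p)\ge\tau$, then $x_p$ is within $O(e^{-\tau})$ of the line given by the largest (weighted) row of $g$. At a finite place the implied constant is $1$.

The determinant of three noncollinear $x_p$ is a nonzero integer of $F$, so all its conjugates are at least $e^{-O(t_0)}$. Hence for each $\sigma$ the points with $e_\sigma(p)\ge Ct_0$ are collinear, and they carry few incidences.

\textit{The finite places.} Let $e(p)=\sum_ve_v(p)$, and let $\bar e$ be its mean over the points of $J_0$. We have $e_v(p)\le U_v:=\log(\|g\|_v^3/|\det g|_v)$. In the small frame, let $\phi_v(p,\ell)=-\log\dist_v(p,\ell)$, or $0$ if $p\in\ell$. The product formula gives $\sum_v\phi_v(p,\ell)\le\log H(p)+\log H(\ell)\lesssim t_0$. For a uniformly random point and line, Lemma \ref{spread} gives
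\[
\Pr(e_v\ge\tau)\le E^{-1}+C_\epsilon E^\epsilon\Pr(\phi_v\ge c_\epsilon\tau).
\]
Integrate over $0<\tau\le U_v$ and sum over $v$. With $U=\sum_vU_v$, we obtain
\begin{equation}\label{ebar}
\bar e\le U/E+C_\epsilon E^\epsilon t_0 .
\end{equation}

Discard the points with $e(p)>C\bar e$ and the collinear exceptions above, and prune. We bound $U$ using the fact that the cell is small in the real metric. Choose a remaining point $p_1$, two lines through it, and further points $p_2,p_3$ on these lines. Put
\[
\Delta_w=\log\frac{\|\hat p_1\|_w\|\hat p_2\|_w\|\hat p_3\|_w}{|\det(\hat p_1,\hat p_2,\hat p_3)|_w}\ge0 .
\]
The product formula gives $\sum_w\Delta_w=\sum_i\log H(p_i)\le\log(a^2b)+3E$. Our triangle has two sides of length $O(s/a)$ meeting at an angle $O(s/b)$. So the identity embedding alone contributes at least $\log(a^2b/s^3)-O(1)$, and $\sum_v\Delta_v\le3E+3\log s+O(1)$. On the other hand, substituting $\hat p_i=\theta_{p_i}gx_{p_i}$ gives $\Delta_v\ge U_v-\sum_ie_v(p_i)$. Therefore $U\lesssim E+\log s+\bar e$. Now \eqref{ebar} gives $\bar e\lesssim_\epsilon E^\epsilon t_0$.

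\textit{Conclusion.} For the remaining points we use
\[
\log|\theta_p|_w=\log\|\hat p\|_w-\log\|g\|_w-\log\|x_p\|_w+e_w(p).
\]
By \eqref{rep}, the sequence $(\log|\theta_p/\theta_{p'}|_w)_w$ is within $O_\epsilon(E^\epsilon t_0)$ in $\ell^1$ of a sequence that is zero at the finite places and constant at the $\sigma$. Its sum is zero, so the constant is also $O_\epsilon(E^\epsilon t_0)$. Thus $h(\theta_p/\theta_{p'})\lesssim_\epsilon E^\epsilon t_0$ for every $\epsilon>0$. Three collinear $x_p$ satisfy a relation with coefficients of height $O(t_0)$, and this gives the required relation among the $\hat p$.
\end{proof}

\section{An inverse Szemer\'edi--Trotter theorem}

We need one result from additive combinatorics. A \emph{progression} of rank $r$ is a set
\[
\Pi=\Big\{\sum_{i\le r}n_iu_i:\ n_i\in\mathbb Z,\ |n_i|\le N_i\Big\},
\]
and $T\Pi$ denotes its $T$-fold sumset. We have $|T\Pi|\le(2T+1)^r|\Pi|$.

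\begin{thm}[Balog--Szemer\'edi--Gowers, Sanders]\label{freiman}
Let $A_1,A_2,A_3$ be sets of at most $M$ elements in a torsion-free abelian group, and let $\Lambda\ge3$. Let $G\subset A_1\times A_2$ consist of at least $M^2/\Lambda$ pairs whose sums lie in $A_3$. Then there is a progression $\Pi$ of rank at most $\log^C\Lambda$, with at most $M\exp(\log^C\Lambda)$ elements, such that $|G\cap\Pi^2|\ge M^2\exp(-\log^C\Lambda)$.
\end{thm}

Indeed, the graph form of the Balog--Szemer\'edi--Gowers theorem \cite{Bo,TV} gives subsets $A_1',A_2'$ spanning $M^2/\Lambda^C$ pairs of $G$, with $|A_1'+A_2'|\le\Lambda^CM$. By Sanders's theorem \cite[Theorem 1.1]{Sa} and Ruzsa's covering lemma, both are covered by $\exp(\log^C\Lambda)$ translates of a progression with the stated bounds. Take the best pair of translates and add two generators.

\begin{proof}[Proof of Theorem \ref{main}]
By duality assume $m\le n$, so that $a\le b\le a^{3/\gamma}$. Suppose the theorem fails for some $K$ and $\gamma$, and take counterexamples with $C\to\infty$. Any single incidence can be moved into a standard example, so $a\to\infty$. We suppress the index, and all statements are meant along a fixed nonprincipal ultrafilter. Prune $J$, and take $F_0$ from Corollary \ref{crude} and $c_0$ from Lemma \ref{saturate}.

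Consider the numbers $E\ge0$ for which a set of points of size at least $c_0$ is defined over a subfield $F\subset F_0$ and has $H\le m^{1/3}e^E$, for some real projective coordinates and some weights. Choose such data with $E$ within $1$ of the infimum. We may regard $F$ as fixed. By Corollary \ref{crude} and Lemma \ref{saturate}, $E\le(\log a)^{O(1)}$.

Suppose $E$ is bounded. Then Lemma \ref{saturate} gives $\gtrsim(mn)^{2/3}$ incidences between points of height $O(m^{1/3})$ and lines of height $O(n^{1/3})$. By \eqref{rep} they lie in the standard example with
\[
X_i=Cm^{1/3d}/\lambda_i,\qquad Y_i=Cn^{1/3d}\lambda_i .
\]
All these numbers are at least $1$, since the points are not collinear and the lines are not concurrent. This is the conclusion of the theorem, contrary to assumption.

So $E\to\infty$. Call a quantity \emph{small} if it is at most $E^{o(1)}$, and write $A\lessapprox B$ if $A\le e^{\text{small}}B$. Note that $e^{\text{small}}=a^{o(1)}$. We shall find $\gtrapprox m$ points that are defined over a subfield of $F$ and have height $\lessapprox m^{1/3}$, for new coordinates and weights. Lemma \ref{saturate} then shows that $E$ is small, which is the desired contradiction.

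\bigskip
\textit{Step 1: a cell and a progression.} Let $J_1\subset J$ be a regular $(a,b)$-configuration on the points of height at most $m^{1/3}e^E$. Take $t$ from Proposition \ref{relations}, increased if necessary so that $t\ge\log E$. Put $t_1=t(\log E^{10})^C$, and let $R$ be the integer part of $\exp(t_1^{C_1})$, for a large absolute constant $C_1$. Thus $E^{10}\le R\lessapprox1$.

Fix an affine chart containing all the points. On each line of $J_1$, keep the incidences of the middle third of its points. Cut the segment they span into $\lceil a/R\rceil$ intervals of equal length. Apply Proposition \ref{relations} with $s=R$ and these intervals, and prune. We get a regular $(R,b)$-configuration $Q$ in which the relations between collinear points have coefficients with small $h$. It also has the following property.

\begin{quote}
$(*)$ If $q,q'$ are distinct points of a line $\ell$ of $Q$, then $\gtrsim a$ points of $\ell$ in $J_1$ have the form $q+u(q'-q)$ with $|u|\gtrsim a/R$.
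\end{quote}

Indeed, one of the two outer thirds is separated from $q$ by at least half the length of the middle third.

Apply Proposition \ref{relations} again, inside $Q$, with $s=E^{10}$. We get $O(E^{20}b)$ points and $\gtrsim b^2$ lines, each containing a triple with $\hat p_3=\theta_1\hat p_1+\theta_2\hat p_2$ and $h(\theta_i)\le t_1$. One pair $(\theta_1,\theta_2)$ occurs for $b^2e^{-O(t_1)}$ of the lines. If $C_1$ is large enough, Theorem \ref{freiman} gives a progression $\Pi\subset F^3$ of small rank, with $|\Pi|\lessapprox b$, such that
\begin{equation}\label{start}
\text{at least $b^2R^{-1/2}$ lines of $Q$ have points with }\theta_1\hat p_1,\ \theta_2\hat p_2\in\Pi .
\end{equation}
In particular $|\Pi|\gtrapprox b$.

\bigskip
\textit{Step 2: the field of multipliers.} This step follows the idea of Katz and Tao \cite{KT}. Call $\theta\in F$ \emph{good} if $h(\theta)$ is small and $|\Pi+\theta\cdot\Pi|\lessapprox b$. By the Pl\"unnecke--Ruzsa inequalities \cite{TV}, sums and products of good elements are good. Rationals with small $h$ are good, because $\Pi$ has small rank.

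Let $F'\subset F$ be the compositum of the fields $\QQ(\theta)$ with $\theta$ good. Finitely many good elements generate it. By Cramer's rule, each fixed element of $F'$ is a polynomial of bounded degree in them, with rational coefficients of small $h$. So it is good. Let $\omega_1=1,\omega_2,\dots$ be an integral basis of $F'$. Then $\Pi'=\sum_j\omega_j\cdot\Pi$ is a progression of small rank with $|\Pi'|\lessapprox b$.

Let $T\lessapprox1$. A \emph{$T$-representative} of a point $p$ of $Q$ is a nonzero vector $\theta\hat p\in T\Pi'$ with $h(\theta)\le\log T$. Call a line of $Q$ \emph{bad} if two of its points have $T$-representatives $y,y'$ and a third point is $[y+\theta y']$ with $\theta\notin F'$.

There are at most $b^2/R$ bad lines. Suppose otherwise. On a bad line the third point satisfies $\hat p=\theta'(y+\theta y')$ with $h(\theta)$ and $h(\theta')$ small. By pigeonholing we fix $\theta$ and $\theta'$. Put $\cY=T\Pi'$, so that $|3\cY|\lessapprox b$. Then $\gtrapprox b^2$ pairs in $\cY^2$ have $y+\theta y'$ in a set of $\lessapprox b$ vectors. By Cauchy--Schwarz, $Z=(\cY-\cY)\cap\theta\cdot(\cY-\cY)$ has $\gtrapprox b$ elements. Ruzsa's triangle inequality gives
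\[
|\Pi+\theta\cdot\Pi|\le\frac{|\Pi+Z|\,|Z+\theta\cdot\Pi|}{|Z|}\lessapprox b .
\]
So $\theta$ is good, contradicting $\theta\notin F'$.

\bigskip
\textit{Step 3: representing a dense part of the cell.} Suppose a line is not bad and two of its points have $T_0$-representatives $y,y'$, where $T_0\le T$. Clearing denominators, each of its other points is $[\alpha y+\alpha'y']$ with $\alpha,\alpha'\in\OO_{F'}$. This vector is a $T_1$-representative, where $\log T_1\lesssim\log T_0+t(\log R)^C$.

Start with the lines in \eqref{start}, which have size at least $R^{-3/2}$ in $Q$, and discard the bad ones. The points on the rest have size $\gtrsim R^{-3/4}$, by the dual of Lemma \ref{expand}. Continue with Lemma \ref{expand} and its dual, discarding the bad lines each time. After $O(\log\log R)$ rounds we have lines of size $\gtrsim1$. The logarithm of the level of the representatives has grown to at most $t(\log R)^{O(1)}$, which is small, and we take this value as $\log T$ from the outset.

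We obtain an $(R,b)$-configuration $Q'\subset Q$ with no bad lines, in which each point $p$ has a $T$-representative $y_p$. Any three distinct points of a line of $Q'$ satisfy
\begin{equation}\label{integral}
\alpha_1y_{p_1}+\alpha_2y_{p_2}+\alpha_3y_{p_3}=0,\qquad0\ne\alpha_i\in\OO_{F'} .
\end{equation}
All conjugates of the $\alpha_i$ are at most $T'/3$, for some $T'\lessapprox1$.

\bigskip
\textit{Step 4: the cell is a lattice.} Let $\Pi$ have generators $u_1,\dots,u_r$ and lengths $N_i\ge1$. Put
\[
M=\OO_{F'}^r,\qquad\pi(z)=\sum z_iu_i,\qquad B=\{z:|\sigma z_i|\le CTN_i\text{ for all }i,\sigma\}.
\]
Then $B$ is admissible, $\pi(M\cap B)$ contains every $y_p$, and $|\pi(M\cap B)|\lessapprox b$.

We remove short vectors from the kernel, as in \cite{Bi}. If $\pi(z)=0$ for some nonzero $z\in M\cap T'B$, replace $M$ by $M/(M\cap F'z)$ and $B$ by its image. A lattice point of the new body lifts to $M\cap CT'B$. That set is covered by $(CT')^{rd}$ translates of $M\cap B$, so $|\pi(M\cap B)|$ grows by at most this factor. After at most $r$ such steps, $\pi$ has no nonzero kernel element in $T'B$. As $r$ is small, we then have $|M\cap B|=|\pi(M\cap B)|\lessapprox b$.

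Each $y_p$ has a unique lift $\tilde y_p\in M\cap B$. The relations \eqref{integral} hold for the lifts, because their left sides lie in $T'B\cap\ker\pi$.

We use rigidity to show that most of the lifts span only three dimensions. Let $S$ be the set given by Theorem \ref{rigid} for $Q'$. Let $\zeta$ be an $F'$-linear functional on $M\otimes\QQ$, and let $e\in\CC^3$ be a nonzero vector not representing a point of $Q'$. On each line, $\zeta(\tilde y_p)$ is a linear function of $y_p$. So $\dot y_p=\zeta(\tilde y_p)e$ extends to a deformation of $Q'$. Hence there is a matrix $A$ with
\[
\zeta(\tilde y_p)e\in Ay_p+\CC y_p\qquad\text{for all }p\in S .
\]
The quadratic form $\det(Ay,y,e)$ vanishes on $S$. The points on a conic carry only $O(R^2b+Rb^2)$ incidences, so the form vanishes identically. It follows that $Ay=cy+\varphi(y)e$ for a scalar $c$ and a linear form $\varphi$. Thus $\zeta(\tilde y_p)=\varphi(y_p)$ on $S$.

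This holds for every $\zeta$. So the $\tilde y_p$ with $p\in S$ span an $F'$-space $V$ of dimension at most $3$. Since $S$ is not collinear, $\pi$ maps a basis of $V$ to a basis of $\RR^3$. In these coordinates $S$ is defined over $F'$.

By van der Corput's form of Minkowski's theorem, the volume of $B\cap(V\otimes\RR)$ is $\lesssim|M\cap B|$ times the covolume of $M\cap V$. Lemma \ref{box} now provides coordinates and weights over $F'$ in which
\[
H(p)\lessapprox b^{1/3}\qquad\text{for all }p\in S .
\]
Heights and distances will refer to these data from now on.

\bigskip
\textit{Step 5: from the cell to the whole configuration.} There are $\gtrsim Rb^2$ lines of $Q'$ with at least two points in $S$. Those of height at most $b^{2/3}$ either number $O(b^2)$, or are concurrent and number $O(R^2b)$. Let $Y$ be the set of the others. If $\ell\in Y$ has points $q,q'\in S$, then \eqref{join} gives
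\[
b^{2/3}<H(\ell)\lessapprox b^{2/3},\qquad\dist(q,q')\gtrapprox1 .
\]

Call the points of $\ell$ given by $(*)$ \emph{far}. Represent $q$ and $q'$ by their vectors in the affine chart of Step 1, viewed as a plane in $\RR^3$. Then $\|q'-q\|\gtrapprox\|q\|$. So a far point $q+u(q'-q)$ is within some $\rho\lessapprox1/a$ of $[q'-q]$. Thus the far points of $\ell$ lie in an arc of length $O(\rho)$, and they are within $\rho$ of the line at infinity of that chart.

Let $r(p)$ be the number of lines of $Y$ through $p$. If $r(p)\ge2$, then $p$ is defined over $F'$, and the dual of \eqref{join} gives
\begin{equation}\label{rich}
H(p)\lessapprox b^{4/3}/r(p).
\end{equation}
Suppose half of the far points of some $\ell\in Y$ have $r(p)\ge r_0\ge2$. Two of them are within $O(\rho/a)$ of each other, so \eqref{join} and \eqref{rich} give
\[
b^{2/3}<H(\ell)\lessapprox b^{8/3}r_0^{-2}a^{-2}.
\]
That is, $r_0\lessapprox b/a$. We can therefore fix $r_0\lessapprox b/a$ so that on every line of $Y$ at least half of the far points have $r(p)<r_0$. This gives $\gtrsim Rab^2$ incidences. The points with $r(p)<2b/a$ account for only $O(ab^2)$ of them. Hence there are
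\[
\gtrsim Rab^2/r_0\gtrapprox a^2b
\]
far points with $r(p)\ge2b/a$.

By \eqref{rich}, these points have height $\lessapprox ab^{1/3}$. Their representatives \eqref{rep} lie in a product of balls of volume $\lessapprox a^3b$. At the identity embedding they also lie in a slab of relative width $O(\rho)$ around the plane representing the line at infinity. So they lie in an admissible body of volume $\lessapprox a^3b\rho\lessapprox a^2b$.

A last application of Lemma \ref{box} gives coordinates and weights over $F'$ in which these $\gtrapprox m$ points have height $\lessapprox m^{1/3}$. This is what we set out to find.
\end{proof}

\end{document}
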